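\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=red]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{hypothesis}{Hypothesis}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Bern}{\mathrm{Bern}}
\newcommand{\Binom}{\mathrm{Binom}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\PC}{\textsf{PC}}
\newcommand{\kPC}{$k$-\textsf{PC}}
\newcommand{\PDS}{\textsf{PDS}}
\newcommand{\eps}{\epsilon}

\title{Computational Lower Bounds for Community Recovery\\ up to the Spectral Threshold}
\author{Claude}
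\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the complexity of locating a community of about $K$ vertices, with edge probability $p$, planted in the Erd\H{o}s--R\'enyi graph $\calG(N,q)$. Assume the $k$-partite planted clique hypothesis, and let $(p-q)/q$ be polynomially small. We show that if $K^2(p-q)^2/q\le N^{1-\eps}\sqrt q$, then no polynomial-time algorithm decides whether a given vertex is in the community better than random guessing. For $q=N^{-o(1)}$ this matches the known algorithms and establishes the planted dense subgraph recovery conjecture. For sparser graphs the bound lies strictly beyond the detection threshold, and it tends to the bound of Hajek, Wu and Xu as $(p-q)/q$ approaches a constant. The same reduction gives the exact limiting error of the best polynomial-time test for the presence of the community, which is attained by counting edges. Under the ordinary planted clique hypothesis, we obtain the spectral threshold in dense graphs when a vanishing fraction of the community is allowed larger edge probabilities.
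\end{abstract}

\section{Introduction}

A small dense community in a large random graph raises two questions: whether it is there, and where it is. Hajek, Wu and Xu \cite{HWX15} located the computational threshold of the first by a reduction from planted clique. Their lower bound carries over to the second, but stops well short of the best recovery algorithms, and they left the region in between open. This paper gives a reduction that enters this region and, for dense graphs, covers all of it.

We use the planted dense subgraph (\PDS) model of \cite{HWX15}. In $\calG(N,K,p,q)$, each vertex of $[N]$ joins a set $S$ independently with probability $\rho=K/N$. Given $S$, edges are independent, with probability $p>q$ inside $S$ and $q$ elsewhere.

\begin{definition}
The \emph{detection} problem is to test $\Prob_0=\calG(N,q)$ against $\Prob_1=\calG(N,K,p,q)$. The \emph{membership} problem is to test $1\notin S$ against $1\in S$, given $G\sim\Prob_1$.
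\end{definition}

Membership testing is a weak form of recovery, so its hardness also rules out exact and approximate recovery. Our assumptions concern the following two problems.

\begin{definition}
In both problems, the null hypothesis $H_0^{\rm C}$ is $\calG(n,1/2)$, and under the alternative $H_1^{\rm C}$ a set $C$ of $k$ vertices is made into a clique. In $\PC(n,k)$, the set $C$ is uniformly random. In \kPC$(n,k)$, the $n=kb$ vertices are divided into $k$ known parts of size $b$, and $C$ contains one uniformly random vertex from each part.
\end{definition}

\begin{hypothesis}[\PC]\label{hyp:pc}
Along any sequence with $n\to\infty$ and $\limsup\log k/\log n<1/2$, every polynomial-time test for $\PC(n,k)$ has Type-I+II error probability at least $1-o(1)$.
\end{hypothesis}

\begin{hypothesis}[\kPC]\label{hyp:kpc}
The same holds for \kPC$(n,k)$.
\end{hypothesis}

Hypothesis~\ref{hyp:kpc} is due to Brennan and Bresler \cite{BB20}, and it underlies the best previous lower bound for recovery \cite{BJ23}. It implies Hypothesis~\ref{hyp:pc}; we do not know whether the converse holds. We use both only at edge density $1/2$.

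\subsection{Main Results}

Consider the regime
\begin{equation}\label{eq:scaling}
q=N^{-\kappa+o(1)},\qquad \frac{(p-q)^2}{q}=N^{-\alpha+o(1)},\qquad K=N^{\beta+o(1)},
\end{equation}
with $q$ bounded away from $1$ and $0\le\kappa\le\alpha$. Dense graphs have $\kappa=0$. The case $p=cq$ treated in \cite{HWX15} has $\kappa=\alpha$. Recovery is statistically possible when $\beta>\alpha$, and is possible in polynomial time when $\beta>\frac12+\frac\alpha2$, the spectral threshold. The \emph{\PDS\ recovery conjecture} \cite{CX16,HWX15,BBH18} asserts that the latter condition cannot be improved. The main theorem of \cite{HWX15} gives hardness of detection, and hence of recovery, for $\alpha<\beta<\frac12+\frac\alpha4$.

For every $\kappa<\alpha$ we prove the following under Hypothesis~\ref{hyp:kpc}.
\begin{itemize}
\item \textbf{Recovery} (Theorem~\ref{thm:main}). No polynomial-time membership test beats random guessing if
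\begin{equation}\label{eq:line}
\alpha<\beta<\frac12+\frac\alpha2-\frac\kappa4 .
\end{equation}
The upper limit is strictly larger than $\frac12+\frac\alpha4$. For $\kappa=0$ it is optimal and proves the recovery conjecture; see Fig.~\ref{fig:phase}. The best previous bound for $\kappa=0$ was $\beta<\frac12+\frac\alpha3$ \cite{BJ23}.
\item \textbf{Detection} (Theorem~\ref{thm:detect}). If $K^2(p-q)/(N\sqrt{2q(1-q)})\to\xi<\infty$, then the least Type-I+II error of polynomial-time tests tends to $2\Phi(-\xi/2)$, and the edge count attains it. The case $\xi=0$ includes the region $\alpha<\beta<\frac12+\frac\alpha4$. The case $\xi>0$ lies on its boundary, where \cite{HWX15} raised the possibility that something better than edge counting is needed.
\end{itemize}
Section~\ref{sec:ext} extends the recovery bound to communities of fixed size and to Gaussian submatrix localization. It also gives a version that needs only Hypothesis~\ref{hyp:pc}.

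We do not prove the conjecture for all densities. For $\kappa>0$ a strip of width $\kappa/4$ remains open. At the endpoint $p=cq$, the line \eqref{eq:line} is that of \cite{HWX15}, and we add nothing to their result there.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=5.5,font=\small]
\fill[black!20] (0,0)--(1,0)--(1,1)--cycle;
\fill[green!40] (0,.5)--(1,1)--(0,1)--cycle;
\fill[red!25] (0,0)--(.75,.75)--(0,.5)--cycle;
\fill[red!75] (0,.5)--(.75,.75)--(1,1)--cycle;
\draw[dashed] (0,.5)--(.6667,.6667);
\draw[->] (0,0)--(1.08,0) node[below]{$\alpha$};
\draw[->] (0,0)--(0,1.08) node[left]{$\beta$};
\node[left] at (0,.5){$1/2$}; \node[left] at (0,1){$1$};
\node[below] at (1,0){$1$}; \node[below left] at (0,0){$0$};
\node at (.68,.28){impossible}; \node at (.28,.85){simple};
\node at (.16,.37){hard}; \node[rotate=26] at (.69,.79){new};
\end{tikzpicture}
\caption{Recovery in dense graphs ($\kappa=0$). The dashed line is the detection threshold $\beta=\frac12+\frac\alpha4$. Hardness was known in the light red region \cite{BJ23}. Theorem~\ref{thm:main} adds the dark red region.}
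\label{fig:phase}
\end{figure}

\subsection{Connections to the Literature}

\paragraph{Lower bounds for detection.}
Ma and Wu \cite{MW15} reduced planted clique to Gaussian submatrix detection. Brennan, Bresler and Huleihel \cite{BBH18,BBH19} extended the threshold of \cite{HWX15} to the general scaling \eqref{eq:scaling}. These results identify the exponent and do not cover the boundary.

\paragraph{Lower bounds for recovery.}
The conjecture is supported by lower bounds for low-degree polynomials \cite{SW22,SW25}, and by arguments conditional on the low-degree heuristic \cite{Li26}. Reductions have reached the spectral threshold in modified models, with dependent noise \cite{CLR17} or with an adversary who deletes edges outside the community \cite{BB20}.

The closest work is that of Bresler and Jiang \cite{BJ23}. For dense graphs and $\beta<\frac12+\frac\alpha3$, they show under the \kPC\ hypothesis that $\Prob_1$ is indistinguishable from an Erd\H{o}s--R\'enyi graph of the same edge density. This gives their recovery bound. It also gives the dense case of Theorem~\ref{thm:detect} along the parameter sequences they treat. Beyond their line, the empirical variance of the degrees distinguishes the two distributions, so that comparison cannot be pushed further.

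\paragraph{Techniques.}
We borrow rejection kernels from \cite{MW15,BBH18}, the planting of diagonal entries from \cite{BBH19,BB20}, and blockwise rotations from \cite{BB20,BJ23}. The passage to a sparse graph by giving each vertex a random parent is from \cite{HWX15}. The amplification used for Theorem~\ref{thm:main} is in the spirit of \cite{HS24}.

The new ingredient is the way the rotation is chosen. The reduction first samples several weak Gaussian observations of a community, and only then draws the rotation, from the resulting posterior. The observation process is a discrete form of stochastic localization \cite{Eld13,EM22}, and the successive conditioning resembles that of Bolthausen \cite{Bol14}.

\subsection{Notation}

We write $\delta=(p-q)/q$, $\Phi$ for the standard normal distribution function, $\one_C$ for the indicator vector of $C$, and $J=\one\one^\top$. The norm $\|\cdot\|$ is the Euclidean or operator norm. The space $\Sym_n$ of symmetric matrices carries the inner product $\frac12\mathrm{tr}(AB)$. Its standard Gaussian element is the GOE matrix, with independent $\mathcal N(0,1)$ entries above the diagonal and $\mathcal N(0,2)$ entries on it. Two random objects are \emph{close} if their laws are at total variation distance $o(1)$. Inequalities are asserted for all large $N$.

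Algorithms are randomized and may depend on the parameters, all of which are at least inverse polynomial in $N$. We describe them with real arithmetic. The final output of each reduction is discrete, and polynomially many bits of precision change its law by $o(1)$; see \cite{MW15}.

\section{Statistical and Algorithmic Benchmarks}

Throughout, $\eps>0$ is fixed and
\begin{equation}\label{eq:reg}
q\le1-\eps,\qquad 0<\delta\le N^{-\eps},\qquad N^{\eps}/\sqrt q\le K\le N/4 .
\end{equation}
Under \eqref{eq:scaling}, this holds for some $\eps$ whenever $\kappa<\alpha<\beta<1$.

For recovery, Chen and Xu \cite{CX16} show that maximum likelihood succeeds when $\beta>\alpha$, and that a convex relaxation succeeds when $\beta>\frac12+\frac\alpha2$. For detection, the benchmark is the number of edges $T_{\rm lin}$. Put
\[
q'=q+\rho^2(p-q),\qquad \xi_N=\frac{K^2(p-q)}{N\sqrt{2q(1-q)}} .
\]

\begin{proposition}\label{prop:count}
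Assume \eqref{eq:reg} and $\xi_N\to\xi<\infty$. The test that rejects $\Prob_0$ when $T_{\rm lin}>\binom N2\frac{q+q'}2$ has Type-I+II error tending to $2\Phi(-\xi/2)$. Moreover,
$1-d_{\rm TV}(\calG(N,q),\calG(N,q'))\to2\Phi(-\xi/2)$.
\end{proposition}

\section{Computational Lower Bounds}\label{sec:comp}

The reduction first maps \kPC\ to a Gaussian matrix $\lambda xx^\top+W$ with $x\in\{0,1\}^n$, and then maps this matrix to a graph. All proofs are in Appendix~\ref{app}. We start with two standard tools.

\begin{lemma}\label{lem:kernel}
Let $0<\Delta\le1/2$. Let $P\ll Q$ be distributions such that $|dP/dQ-1|\le\Delta/2$ on a set $E$ with $P(E^c),Q(E^c)\le\eta<1$. There is a Markov kernel that, for every $\vartheta\in[0,1]$, maps $\Bern(\frac12+\vartheta\Delta)$ to within total variation $\eta$ of $Q+\vartheta(P-Q)$.
\end{lemma}

In the next lemma, $\PC(n,k)$ is regarded as having a single part, of size $b=n$.

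\begin{lemma}\label{lem:gauss}
Let $k=o(b)$ and $\theta=1/\log n$. Given an instance of \kPC$(n,k)$ or $\PC(n,k)$, one can in polynomial time enlarge each part to $m=4b$ vertices, relabel them, and produce $X\in\Sym_{4n}$ with the following properties.

Under $H_1^{\rm C}$, the pair $(C,X)$ is close to $(C,\theta\one_C\one_C^\top+W_0)$. Here $C$ is uniform among the sets with the prescribed number of vertices in each enlarged part, and $W_0$ is an independent GOE matrix. For \kPC\ under $H_0^{\rm C}$, the matrix $X$ is close to $W_0$.
\end{lemma}

\paragraph{The idea.}
Divide $[n]$ into $k$ blocks of length $b$. Let $\pi$ be the uniform distribution on the vectors in $\{0,1\}^n$ with exactly $h$ ones in each block, and let $\rho_0=h/b$. Give each vertex $a$ of part $I$ a \emph{candidate} $r_{I,a}$ for the restriction of $x$ to block $I$. The clique then selects one candidate per block, and so defines $x$.

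Let $\nu$ be the mean of the candidates, and let $U$ have the centered candidates as columns. Then $\|U\|$ is small, and $UXU^\top$ carries the signal $(x-\nu)(x-\nu)^\top$. The missing terms $\nu x^\top+x\nu^\top$ can be built from a weak noisy observation of $x$, but the reduction does not know $x$.

We therefore sample the observation first and draw the candidates from the posterior. This moves $\nu$, so a second observation is needed to account for the change, and so on. Below the spectral threshold each correction is polynomially smaller than the previous one, and a bounded number of rounds is enough.

\paragraph{From the clique to a Gaussian matrix.}
Fix $\eps_0>0$ and suppose that
\begin{equation}\label{eq:gpar}
n=kb,\qquad k=o(b),\qquad n^{\eps_0}\le h\le b/3,\qquad 0<\lambda h\le n^{-\eps_0}.
\end{equation}
Set
\[
\zeta=\lambda\rho_0\sqrt n\log^2n,\qquad t=\lceil4/\eps_0\rceil,\qquad s_j=\zeta^j,\qquad\sigma=(t+1)^{-1/2}.
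\]
Since $\rho_0\sqrt n\le h$, we have $\zeta\le n^{-\eps_0/2}$ and $s_t\le n^{-2}$.

For a linear map $T$ from a Euclidean space to $\Sym_n$, define
\[
\mathsf N_T(y)=Ty+(\sigma^2\mathrm{Id}-TT^*)^{1/2}g ,
\]
where $g$ is a fresh GOE matrix and $T$ is replaced by $0$ if $\|T\|>\sigma$. If $z$ is standard Gaussian, then $\mathsf N_T(z)$ is $\sigma$ times a GOE matrix, whatever $T$ is.

Given $X$ from Lemma~\ref{lem:gauss}, proceed as follows.
\begin{enumerate}
\item Draw $x^\circ\sim\pi$ and, independently for $1\le j\le t$, draw $y_j\sim\mathcal N(s_jx^\circ,\mathrm{Id})$. Discard $x^\circ$. Let $\pi_j$ be the posterior of $x^\circ$ given $y_1,\dots,y_j$, and let $\mu_j$ be its mean. Put
\[
d_0=\mu_0=\rho_0\one,\qquad d_j=\mu_j-\mu_{j-1},\qquad\nu=\mu_{t-1}.
\]
\item For $I\in[k]$ and $a\in[m]$, draw $r_{I,a}$ independently from the marginal of $\pi_t$ on block $I$. Let $U$ be the $n\times km$ matrix whose column $(I,a)$ equals $r_{I,a}-\nu$ on block $I$ and vanishes elsewhere.
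\item Define
\[
T_j(y)=\frac{\lambda}{s_j}\big(d_{j-1}y^\top+yd_{j-1}^\top\big)\quad(1\le j\le t),\qquad T_{t+1}(X)=\frac\lambda\theta\,UXU^\top,
\]
and output
\begin{equation}\label{eq:Y}
Y=\sum_{j=1}^t\mathsf N_{T_j}(y_j)+\mathsf N_{T_{t+1}}(X)-\lambda\nu\nu^\top .
\end{equation}
\end{enumerate}
Under $H_1^{\rm C}$, let $a_I$ be the clique vertex in part $I$, and let $x$ equal $r_{I,a_I}$ on block $I$.

\begin{proposition}\label{prop:gauss}
Under \eqref{eq:gpar}, the procedure runs in polynomial time. With probability $1-o(1)$, the candidates within each block are distinct. Moreover:
\begin{enumerate}
\item[(a)] Under $H_1^{\rm C}$, the pair $(x,Y)$ is close to $(x,\lambda xx^\top+W)$, where $x\sim\pi$ and $W$ is an independent GOE matrix.
\item[(b)] Under $H_0^{\rm C}$, if $\lambda(1+\lambda\rho_0^2n)^3\le n^{-\eps_0}$, then $Y$ is close to $\lambda\rho_0^2J+W$.
\end{enumerate}
\end{proposition}

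\paragraph{From the Gaussian matrix to a graph.}
Assume \eqref{eq:reg} and
\begin{equation}\label{eq:snr}
\frac{K^2(p-q)^2}{q}\le N^{1-\eps}\sqrt q .
\end{equation}
Under \eqref{eq:scaling}, the upper limit in \eqref{eq:line} gives \eqref{eq:snr} for some $\eps$. Put $L=\lceil q^{-1/2}\log^2N\rceil$ and $n_*=N/L$, and run the procedure above with $\eps_0=\eps/8$ and
\begin{equation}\label{eq:choice}
b=\big\lceil N^{\eps/8}\max\{\sqrt{n_*},1/\rho\}\big\rceil,\quad k=\lfloor n_*/b\rfloor,\quad h=\lceil\rho b\rceil,\quad\lambda=\delta\log^6N .
\end{equation}
Independently, each vertex of $[N]$ is an \emph{orphan} with probability $1-\rho/\rho_0$, and otherwise picks a uniform parent in $[n]$. Pairs containing an orphan are joined independently with probability $q$.

For $i\le j$, consider the $M$ pairs of vertices whose parents are $i$ and $j$. Generate their edges by applying Lemma~\ref{lem:kernel} to the bit $\one\{Y_{ij}>0\}$, with
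\[
P=\Bern(p)^{\otimes M},\qquad Q=\Bern(q)^{\otimes M},\qquad
\Delta=\begin{cases}\Phi(\lambda)-\frac12,&i<j,\\ \Phi(\lambda/\sqrt2)-\frac12,&i=j.\end{cases}
\]
Call the resulting graph $\widetilde G$. If some parent has more than $2L$ children, let $\widetilde G$ be empty instead. Let $\widetilde S$ be the set of vertices whose parent $i$ has $x_i=1$.

\begin{proposition}\label{prop:graph}
Assume \eqref{eq:reg} and \eqref{eq:snr}. Then $N^{\eps/4}\le k\le N^{-\eps/4}b$ and $n\le N$, and the following hold.
\begin{enumerate}
\item[(a)] Under $H_1^{\rm C}$, the pair $(\widetilde G,\widetilde S)$ is close to $(G,S)\sim\calG(N,K,p,q)$. With probability $1-o(1)$, the clique $C$ can be computed in polynomial time from $\widetilde S$ and the random choices of the reduction.
\item[(b)] Under $H_0^{\rm C}$, if $\xi_N=O(1)$, then $\widetilde G$ is close to $\calG(N,q')$.
\end{enumerate}
\end{proposition}

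Part (a) turns a recovery algorithm into an algorithm for finding the clique.

\begin{proposition}\label{prop:list}
Assume Hypothesis~\ref{hyp:kpc}, \eqref{eq:reg} and \eqref{eq:snr}. If a polynomial-time algorithm outputs a list of sets given $G\sim\calG(N,K,p,q)$, then the list contains $S$ with probability $o(1)$.
\end{proposition}

We can now state the main results.

\begin{theorem}\label{thm:main}
Assume Hypothesis~\ref{hyp:kpc}. For every sequence of parameters satisfying \eqref{eq:reg} and \eqref{eq:snr}, and every polynomial-time test $\phi$,
\[
\liminf_{N\to\infty}\ \Prob_1\{\phi(G)=1\mid1\notin S\}+\Prob_1\{\phi(G)=0\mid1\in S\}\ \ge\ 1 .
\]
Consequently, every polynomial-time estimator $\widehat S$ satisfies $\E|\widehat S\cap S|\le\rho\,\E|\widehat S|+o(K)$.
\end{theorem}

\begin{theorem}\label{thm:detect}
Assume Hypothesis~\ref{hyp:kpc}. For every sequence of parameters satisfying \eqref{eq:reg} and $\xi_N\to\xi<\infty$, and every polynomial-time test $\phi$,
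\[
\liminf_{N\to\infty}\ \Prob_0\{\phi(G)=1\}+\Prob_1\{\phi(G)=0\}\ \ge\ 2\Phi(-\xi/2).
\]
The test of Proposition~\ref{prop:count} attains equality.
\end{theorem}

\section{Extensions and Open Problems}\label{sec:ext}

\subsection{Communities of Fixed Size}

The recovery conjecture is usually stated with $S$ uniform among the sets of size exactly $K$ \cite{BBH18,BJ23}. The next result covers this model in the region \eqref{eq:line}, for every $\kappa<\alpha$.

\begin{corollary}\label{cor:fixed}
Assume Hypothesis~\ref{hyp:kpc}, \eqref{eq:reg}, \eqref{eq:snr} and $K(p-q)^2/q\ge N^\eps$. In the fixed-size model, every polynomial-time estimator $\widehat S$ of size $K$ satisfies $\E|\widehat S\cap S|=o(K)$.
\end{corollary}

\subsection{Submatrix Localization}

\begin{corollary}\label{cor:sub}
Assume Hypothesis~\ref{hyp:kpc}. Let $S$ be as in $\calG(N,K,p,q)$, and observe independent variables $Y_{uv}\sim\mathcal N(\lambda\one\{u,v\in S\},1)$ for $u<v$. If $0<\lambda\le N^{-\eps}$, $N^\eps\le K\le N/4$ and $\lambda^2K^2\le N^{1-\eps}$, then the conclusions of Theorem~\ref{thm:main} hold for algorithms that observe $Y$.
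\end{corollary}

\subsection{The Ordinary Planted Clique Hypothesis}

The partition in \kPC\ ensures that the selected candidates do not overlap. Without it, a few vertices are selected more than once. This is harmless if, as in minimax formulations, $p$ is only a lower bound for the edge probabilities within the community.

\begin{theorem}\label{thm:pc}
Assume Hypothesis~\ref{hyp:pc}. Fix $q\in(0,1)$, and let $\sqrt N\le K\le N^{1-\eps}$, $p>q$ and $K^2(p-q)^2\le N^{1-\eps}$. There is a joint distribution of a set $S$, with the same law as in $\calG(N,K,p,q)$, and edge probabilities $(p_{uv})$ such that:
\begin{enumerate}
\item[(a)] $p\le p_{uv}\le q+O(p-q)$ if $u,v\in S$, and $p_{uv}=q$ otherwise;
\item[(b)] for $u,v\in S$, we have $p_{uv}=p$ unless $u$ or $v$ lies in a subset of $S$ of expected size $O(K^2/N)=o(K)$;
\item[(c)] given a graph with independent edges of probabilities $p_{uv}$, every polynomial-time algorithm outputs $S$ with probability $o(1)$.
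\end{enumerate}
\end{theorem}

\subsection{Open Problems}

The main question is whether the factor $\sqrt q$ in \eqref{eq:snr} can be removed. The following count is only a heuristic, but it suggests that a different kind of reduction would be needed. To supply the signal in the community, the clique should have $k^2\gtrsim K^2(p-q)^2/q$ edges. A hard instance with such a clique has at least $k^4$ edges in all, while the output has about $N^2q$. Requiring $k^4\lesssim N^2q$ gives exactly \eqref{eq:snr}.

A second question is whether Theorem~\ref{thm:main} follows from Hypothesis~\ref{hyp:pc} alone.

\appendix
\section{Proofs}\label{app}

\subsection{Proof of Proposition~\ref{prop:count}}

Let $v^2=\binom N2q(1-q)$, which diverges by \eqref{eq:reg}. Consider $T_{\rm lin}$ under $\calG(N,q)$, under $\calG(N,q')$, and under $\Prob_1$ given $S$. In each case it is a sum of independent Bernoulli variables with total variance $(1+o(1))v^2$. Its mean exceeds $\binom N2q$ by, respectively,
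\[
0,\qquad(\xi+o(1))v,\qquad\tbinom{|S|}2(p-q)=(\xi+o_{\Prob}(1))v .
\]
The central limit theorem gives the first claim. The likelihood ratio of $\calG(N,q')$ to $\calG(N,q)$ is increasing in $T_{\rm lin}$, so their total variation distance is attained by a threshold on $T_{\rm lin}$. It therefore tends to $\sup_u\{\Phi(u)-\Phi(u-\xi)\}=1-2\Phi(-\xi/2)$. \qed

\subsection{Proofs of Lemmas~\ref{lem:kernel} and~\ref{lem:gauss}}

\begin{proof}[Proof of Lemma~\ref{lem:kernel}]
Let $P'$ and $Q'$ be $P$ and $Q$ conditioned on $E$. Both $dP/dQ$ on $E$ and $P(E)/Q(E)$ lie in $[1-\Delta/2,1+\Delta/2]$. Hence $|dP'/dQ'-1|\le2\Delta$, and $Q'\pm(P'-Q')/(2\Delta)$ are probability measures. Sample with the plus sign on input $1$ and the minus sign on input $0$. Then $\Bern(\frac12+\vartheta\Delta)$ is mapped to $(1-\vartheta)Q'+\vartheta P'$, which is within $\eta$ of $(1-\vartheta)Q+\vartheta P$.
\end{proof}

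The two output laws have explicit densities, bounded by $2$, with respect to $Q'$. In all our applications they can therefore be sampled efficiently by rejection.

\begin{proof}[Proof of Lemma~\ref{lem:gauss}]
Add $3b$ new vertices to each part, and fill in all new pairs with independent fair bits. Let $\ell\in\{1,k\}$ be the number of clique vertices per part under $H_1^{\rm C}$. For each part, draw $Z\sim\ell+\Binom(m-\ell,1/2)$. Except with probability $e^{-\Omega(b)}$ we have $Z\ge b$. Put ones on the diagonal at the $b$ old vertices and at $Z-b$ new ones, and zeros at the others. Then permute each part uniformly.

Under $H_1^{\rm C}$, condition on the new position of $C$. The off-diagonal entries outside $C\times C$ are fair bits, independent of the diagonal. In each part, the diagonal ones form a uniform $Z$-set containing the $\ell$ clique vertices. Thus, up to negligible error, the matrix is $1$ on $C\times C$ and has independent fair bits elsewhere on and above the diagonal.

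For \kPC\ under $H_0^{\rm C}$, the diagonal of one part has, up to the same error, density $2Z/m$ with respect to fair bits. The corresponding $\chi^2$-divergence is $1/m$. Over all parts it is $(1+1/m)^k-1=o(1)$.

Finally, apply Lemma~\ref{lem:kernel} to each entry with $\Delta=1/2$, $P=\mathcal N(\theta,v)$ and $Q=\mathcal N(0,v)$, where $v=1$ off the diagonal and $v=2$ on it. Taking $E=\{z:|z|\le(\log n)/10\}$ gives an error of $e^{-\Omega(\log^2n)}$ per entry.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:gauss}}\label{app:gauss}

The first lemma shows that the terms of \eqref{eq:Y} add up correctly. We state it for a general prior, since it is used again for Theorem~\ref{thm:pc}.

\begin{lemma}\label{lem:assemble}
Let $x\in\R^n$ be random, and let $y_j=s_jx+z_j$ for $1\le j\le t$, where the $z_j$ are independent standard Gaussian vectors, independent of $x$. Let $\mu_0$ be deterministic and $\mu_j$ a function of $y_1,\dots,y_j$. Put $d_0=\mu_0$, $d_j=\mu_j-\mu_{j-1}$ and $\nu=\mu_{t-1}$.

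Let $(U,C)$ be jointly distributed with these variables in any way such that $U\one_C=x-\nu$. Let $X=\theta\one_C\one_C^\top+W_0$, where $W_0$ is a GOE matrix independent of all of the above. Then there is a GOE matrix $W$, independent of $x$, such that the output \eqref{eq:Y} equals $\lambda xx^\top+W$ on the event $\{\max_{j\le t+1}\|T_j\|\le\sigma\}$.
\end{lemma}

\begin{proof}
Let $W_j=\mathsf N_{T_j}(z_j)$ for $j\le t$ and $W_{t+1}=\mathsf N_{T_{t+1}}(W_0)$, using the same fresh matrices $g_j$ as in \eqref{eq:Y}.

For $j\le t$, condition on $x$ and $(z_i,g_i)_{i<j}$. This fixes $T_j$ and $W_1,\dots,W_{j-1}$, while $(z_j,g_j)$ remains standard Gaussian. So $W_j/\sigma$ is conditionally a GOE matrix. The same is true of $W_{t+1}/\sigma$ after conditioning on $x$, $(z_i,g_i)_{i\le t}$, $U$ and $C$. Hence the matrices $W_j/\sigma$ are independent GOE matrices, independent of $x$. As $(t+1)\sigma^2=1$, the sum $W=\sum_jW_j$ is a GOE matrix independent of $x$.

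On the stated event no $T_j$ is replaced by $0$. Since $\sum_{j=1}^td_{j-1}=\nu$,
\[
Y-W=\lambda(\nu x^\top+x\nu^\top)+\lambda(x-\nu)(x-\nu)^\top-\lambda\nu\nu^\top=\lambda xx^\top .\qedhere
\]
\end{proof}

Next we describe the posterior on a single block.

\begin{lemma}\label{lem:tilt}
For $w\in\R^b$, let $\pi^w(r)\propto e^{\langle w,r\rangle}$ on the vectors $r\in\{0,1\}^b$ with $h$ ones. If $e^{2\|w\|_\infty}\le2$, then the covariance matrix of $\pi^w$ has norm at most $4\rho_0$, and $\max_r\pi^w(r)\le(2\rho_0)^h$.
\end{lemma}

\begin{proof}
For $i\ne j$, exchanging the two coordinates shows that $\Prob\{r_i=1,r_j=0\}\le2\,\Prob\{r_i=0,r_j=1\}$. Thus $\E r_i\le2\E r_j$, and averaging over $j$ gives $\E r_i\le2\rho_0$.

Let $e_\ell$ be the elementary symmetric polynomials in the numbers $e^{w_u}$, $u\ne i,j$. The inequality $\mathrm{Cov}(r_i,r_j)\le0$ is equivalent to $e_{h-2}e_h\le e_{h-1}^2$, which follows from Newton's inequalities. The rows of the covariance matrix sum to zero because $\sum_ir_i$ is constant. So the absolute values in row $i$ sum to $2\mathrm{Var}(r_i)\le4\rho_0$, which bounds the norm.

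Finally, $\pi^w(r)\le2^h/\binom bh\le(2\rho_0)^h$.
\end{proof}

We also use the matrix Chernoff bound \cite[Theorem~1.1]{Tro12} in the following form. If $v_a\in\R^d$ are independent, $\|v_a\|^2\le R$ and $\|\sum_a\E v_av_a^\top\|\le V$, then
\begin{equation}\label{eq:chernoff}
\Prob\Big\{\Big\|\sum_av_av_a^\top\Big\|\ge u\Big\}\le d\,(eV/u)^{u/R}\qquad\text{for }u\ge eV.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:gauss}]
Let $w_j=\sum_{i\le j}s_iy_i$. Since $\|x\|$ is constant on the support of $\pi$, we have $\pi_j(x)\propto\pi(x)e^{\langle w_j,x\rangle}$. This is a product over blocks of measures of the form in Lemma~\ref{lem:tilt}. Their means can be computed, and samples drawn, by the usual recursion for elementary symmetric polynomials. So the procedure runs in polynomial time.

\emph{Norm bounds.} The event $\calE=\{\max_j\|y_j\|_\infty\le\log n\}$ has probability $1-o(1)$. On $\calE$ we have $\|w_j\|_\infty\le2\zeta\log n=o(1)$, so Lemma~\ref{lem:tilt} applies along the segment from $w_{j-1}$ to $w_j$. The derivative of the mean with respect to $w$ is the covariance matrix. Therefore, with $s_0=1$,
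\begin{equation}\label{eq:d}
\|d_j\|\le4\rho_0s_j\sqrt n\log n,\qquad0\le j\le t .
\end{equation}
The map $y\mapsto dy^\top+yd^\top$ has norm at most $\sqrt2\|d\|$. So for $j\le t$,
\begin{equation}\label{eq:T}
\|T_j\|\le\frac{\sqrt2\,\lambda\|d_{j-1}\|}{s_j}\le\frac{4\sqrt2\,\lambda\rho_0\sqrt n\log n}{\zeta}=\frac{4\sqrt2}{\log n}\le\sigma .
\end{equation}

Now condition on observations in $\calE$. On block $I$, the $m$ vectors $r_{I,a}-\mu_t$ are independent and centered. Each has squared norm at most $2h$, and their covariance matrices sum to a matrix of norm at most $4\rho_0m=16h$. By \eqref{eq:chernoff} and a union bound, with probability $1-o(1)$ the matrix with these columns has squared norm at most $h\log^3n$ for every $I$.

Centering at $\nu$ in place of $\mu_t$ changes each norm by at most $\sqrt m\|d_t\|$. This is at most $1$, by \eqref{eq:d} and $s_t\le n^{-2}$. Since $U$ is block diagonal,
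\begin{equation}\label{eq:U}
\|U\|^2\le2h\log^3n,\qquad\|T_{t+1}\|\le\frac\lambda\theta\|U\|^2\le2\lambda h\log^4n\le\sigma .
\end{equation}
Also, by Lemma~\ref{lem:tilt}, two candidates in a block coincide with probability at most $km^2(2/3)^h=o(1)$.

\emph{Part (a).} By Lemma~\ref{lem:gauss}, we may take $X=\theta\one_C\one_C^\top+W_0$. The pair $(C,W_0)$ is independent of the observations and the candidates. So, given $y_1,\dots,y_t$, the selected vector $x$ has law $\pi_t$. It follows that $(x,y_1,\dots,y_t)$ has the same law as $(x^\circ,y_1,\dots,y_t)$. In other words, $x\sim\pi$, and the vectors $z_j=y_j-s_jx$ are independent standard Gaussians, independent of $x$. By construction, $U\one_C=x-\nu$. Lemma~\ref{lem:assemble}, together with \eqref{eq:T} and \eqref{eq:U}, proves (a).

\emph{Part (b).} We may take $X=W_0$. Then $\mathsf N_{T_{t+1}}(X)=\sigma W'$, where $W'$ is a GOE matrix independent of the other terms of \eqref{eq:Y}. Write $\Xi=\lambda\rho_0^2n$, so that $\zeta^2=\lambda\Xi\log^4n$.

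We first compare the law of $(y_j)$ with that of $(s_j\rho_0\one+z_j)$. Let $\tau=\sum_{j=1}^ts_j^2\le2\zeta^2$, and let $x,x'\sim\pi$ be independent. The $\chi^2$-divergence between the two laws satisfies
\[
1+\chi^2=\E\,e^{\tau\langle x-\rho_0\one,\,x'-\rho_0\one\rangle}=\big(\E\,e^{\tau(H-h\rho_0)}\big)^k,
\]
where $H$ is the overlap of two uniform $h$-subsets of $[b]$. By \cite[Theorem~4]{Hoe63}, the moment generating function of $H$ is at most that of $\Binom(h,\rho_0)$. Hence
\[
1+\chi^2\le\exp\big(kh\rho_0(e^\tau-1-\tau)\big)\le\exp(4n\rho_0^2\zeta^4)=\exp(4\lambda\Xi^3\log^8n)\to1 .
\]
We may therefore assume that $y_j=s_j\rho_0\one+z_j$.

The event $\calE$ still has probability $1-o(1)$, and \eqref{eq:d} and \eqref{eq:T} hold on it. As in Lemma~\ref{lem:assemble}, $W=\sum_{j\le t}\mathsf N_{T_j}(z_j)+\sigma W'$ is a GOE matrix. On $\calE$,
\[
Y=\lambda\rho_0(\nu\one^\top+\one\nu^\top)-\lambda\nu\nu^\top+W
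=\lambda\rho_0^2J+W-\lambda(\nu-\rho_0\one)(\nu-\rho_0\one)^\top .
\]
By \eqref{eq:d}, the last term has norm at most
\[
\lambda\|\nu-\rho_0\one\|^2\le64\,\Xi\,\zeta^2\log^2n=64\,\lambda\Xi^2\log^6n=o(1).
\]
Conditionally on $(z_j,g_j)_{j\le t}$, this term is a fixed shift of the Gaussian matrix $\sigma W'$. Removing it therefore costs $o(1)$ in total variation.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:graph}}

\emph{Parameters.} By \eqref{eq:reg}, $n_*\ge\rho n_*=K/L\ge N^\eps/(2\log^2N)$. Thus
\[
n_*/b\ge\tfrac12N^{-\eps/8}\min\{\sqrt{n_*},\rho n_*\}\ge2N^{\eps/4}.
\]
This gives $k\ge N^{\eps/4}$ and $n=(1-o(1))n_*\le N$. Since $b^2\ge N^{\eps/4}n_*$, we also have $k\le N^{-\eps/4}b$.

Next, $h\ge\rho b\ge N^{\eps/8}$, so $\rho\le\rho_0=(1+o(1))\rho\le1/3$. By \eqref{eq:snr}, $\delta^2\rho^2n_*\le K^2\delta^2\sqrt q/N\le N^{-\eps}$. Hence
\[
\lambda h\le4N^{\eps/8}\max\{\delta\rho\sqrt{n_*},\delta\}\log^6N\le N^{-\eps/4}.
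\]
So \eqref{eq:gpar} holds with $\eps_0=\eps/8$.

\emph{The kernels.} The number of children of a parent is binomial with mean $(1+o(1))L$, and $L\ge\log^2N$. So, with probability $1-o(1)$, every parent has between $1$ and $2L$ children. In that case $Mq\le4L^2q\le16\log^4N$ for every pair of parents.

Let $E$ be the event that at most $\log^5N$ of the $M$ edges are present. By the Chernoff bound, $P(E^c)$ and $Q(E^c)$ are at most $2^{-\log^5N}$. On $E$,
\[
-\frac{M\delta q}{1-p}\le\log\frac{dP}{dQ}\le\delta\log^5N .
\]
Hence $|dP/dQ-1|\le2\delta\log^5N\le\lambda/8\le\Delta/2$ on $E$. Lemma~\ref{lem:kernel} applies, and its errors sum to $o(1)$.

\emph{Part (a).} By Proposition~\ref{prop:gauss}(a), we may take $Y=\lambda xx^\top+W$. Given $x$, the bits $\one\{Y_{ij}>0\}$ are independent, with laws $\Bern(\frac12+x_ix_j\Delta)$. So, given $x$ and the parents, and up to a total error of $o(1)$, the edges are independent, with probability $p$ inside $\widetilde S$ and $q$ elsewhere.

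Every $x$ in the support of $\pi$ has exactly $\rho_0n$ ones. Given $x$, the vertices therefore join $\widetilde S$ independently with probability $(\rho/\rho_0)\rho_0=\rho$. This proves the first claim. For the second, $\widetilde S$ determines $x$ when every parent has a child, and $x$ determines $C$ when the candidates in each block are distinct.

\emph{Part (b).} Here $\lambda\rho_0^2n=O(\delta\rho^2N\sqrt q\log^6N)=O(\log^6N)$ and $\lambda\le N^{-\eps}\log^6N$. By Proposition~\ref{prop:gauss}(b), we may take $Y=\lambda\rho_0^2J+W$. The bits are then independent with laws $\Bern(\frac12+\vartheta\Delta)$, where $\vartheta$ takes one value on the diagonal and one off it. As $\lambda\to0$, both values are $(1+o(1))\rho^2$. Given the parents, we may thus assume that the groups of edges are independent, with laws $Q+\vartheta(P-Q)$.

Let $D=(p-q)^2/(q(1-q))$, so that $N^2\rho^4D=2\xi_N^2=O(1)$ and $MD=o(1)$. For a pair $e$ with edge indicator $A_e$, put $\psi_e=(A_e-q)/\sqrt{q(1-q)}$. With respect to $Q$, the laws $Q+\vartheta(P-Q)$ and $\Bern(q')^{\otimes M}$ have densities
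\[
f=1-\vartheta+\vartheta\prod_e(1+\sqrt D\,\psi_e),\qquad f'=\prod_e(1+\rho^2\sqrt D\,\psi_e).
\]
Products of distinct $\psi_e$ are orthonormal under $Q$, and $f\ge1/2$. Therefore
\[
\E_Q\frac{(f'-f)^2}{f}\le2\sum_{j\ge1}\binom MjD^j(\vartheta-\rho^{2j})^2
\le2MD(\vartheta-\rho^2)^2+2\vartheta^2(MD)^2=o(M\rho^4D),
\]
uniformly over the groups.

With probability $1-o(1)$, only $o(N^2)$ pairs contain an orphan. For each of them, the $\chi^2$-divergence of $\Bern(q')$ from $\Bern(q)$ is $\rho^4D$. All the divergences together sum to $o(N^2\rho^4D)=o(1)$. Since $1+\chi^2$ is multiplicative over products, $\widetilde G$ is close to $\calG(N,q')$. \qed

\subsection{Proof of Proposition~\ref{prop:list}}

Suppose that along a subsequence the list contains $S$ with probability at least $\eta>0$. Given an instance of \kPC, form $\widetilde G$ and run the algorithm. Apply the decoder of Proposition~\ref{prop:graph}(a) to each set in the list, and declare $H_1^{\rm C}$ if one of the results is a $k$-clique of the input graph.

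Under $H_1^{\rm C}$ this happens with probability at least $\eta-o(1)$. Under $H_0^{\rm C}$ a $k$-clique exists with probability at most $n^k2^{-\binom k2}=o(1)$. Since $N^{\eps/4}\le n\le N$, the test runs in time polynomial in $n$. Also, $k^2\le nN^{-\eps/4}\le n^{1-\eps/4}$. This contradicts Hypothesis~\ref{hyp:kpc}. \qed

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:detect}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose the first claim fails. Then along a subsequence there are constants $\gamma$ and $\eta>0$ with
\[
\Prob_1\{\phi=1\mid1\notin S\}\le\gamma-\eta,\qquad\Prob_1\{\phi=1\mid1\in S\}\ge\gamma+\eta .
\]
Let $R=\lceil\log^2N\rceil$ and $G\sim\calG(RN,RK,p,q)$. These parameters satisfy \eqref{eq:reg} and \eqref{eq:snr} with $\eps/2$ in place of $\eps$.

For each vertex $v$, fix $R$ disjoint groups of $N-1$ other vertices. Run $\phi$ on the subgraph induced by $v$ and each group, with $v$ labeled $1$. Given whether $v\in S$, the $R$ answers are independent. Their means are at least $\gamma+\eta$ if $v\in S$, and at most $\gamma-\eta$ otherwise. By Hoeffding's inequality, comparing their average with $\gamma$ misclassifies $v$ with probability at most $e^{-2\eta^2R}$. A union bound shows that we recover $S$ exactly with probability $1-o(1)$, contradicting Proposition~\ref{prop:list}.

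For the second claim, permute the vertices at random, run $\widehat S$, and report whether the image of vertex $1$ is selected. The first claim gives
\[
\frac{\E|\widehat S\cap S|}{K}\le\frac{\E|\widehat S\setminus S|}{N-K}+o(1),
\]
which rearranges to the stated bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:detect}]
We have $K^2\delta^2\sqrt q/N\le\sqrt2\,\delta\xi_N$, so \eqref{eq:snr} holds with $\eps/2$. Apply Hypothesis~\ref{hyp:kpc} to the tests $\phi(\widetilde G)$ and $1-\phi(\widetilde G)$. By Proposition~\ref{prop:graph}, the probabilities of $\{\phi=0\}$ under $\Prob_1$ and under $\calG(N,q')$ differ by $o(1)$. Hence
\[
\Prob_0\{\phi=1\}+\Prob_1\{\phi=0\}\ge1-d_{\rm TV}(\calG(N,q),\calG(N,q'))-o(1),
\]
and Proposition~\ref{prop:count} completes the proof.
\end{proof}

\subsection{Proofs of Corollaries~\ref{cor:fixed} and~\ref{cor:sub}}

\begin{proof}[Proof of Corollary~\ref{cor:fixed}]
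We adapt the vertex replacement argument of \cite[Appendix~B]{HWX15}. Suppose that $\Prob\{|\widehat S\cap S|\ge\eta K\}\ge\eta>0$ along a subsequence. The assumptions imply $K\le N^{1-2\eps}$, so $G\sim\calG(2N,4K,p,q)$ satisfies \eqref{eq:reg} and \eqref{eq:snr} with $\eps/2$. From now on, $S$ is the community of $G$. Let $V_1=[N]$ and let $V_2$ be the other $N$ vertices. With probability $1-o(1)$, each half contains at least $K$ elements of $S$.

For each $j\in[N]$, take the subgraph on $V_1$ and resample from $\Bern(q)$ all pairs that meet $\{j+1,\dots,N\}$. Run $\widehat S$ on a random relabeling of this graph, and let $A_j\subset V_1$ be the output in the original labels. When $j$ is the $K$th smallest element of $S$, the input has exactly the fixed-size law. For this $j$, we have $|A_j\cap S|\ge\eta K$ with probability at least $\eta-o(1)$.

Given $S$, the set $A_j$ is independent of the edges between $V_1$ and $V_2$. Select the vertices of $V_2$ with more than $Kq+\eta K(p-q)/2$ neighbors in $A_j$, and call this set $B_j$. If $|A_j\cap S|\ge\eta K$, then by Bernstein's inequality $B_j=S\cap V_2$ except with probability $Ne^{-\Omega(K\delta^2q)}=o(1)$.

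Likewise, with probability $1-o(1)$, the set $S\cap V_1$ consists of the vertices of $V_1$ adjacent to more than a fraction $(p+q)/2$ of $S\cap V_2$. Applying this rule to each $B_j$ gives a list of $N$ sets that contains $S$ with probability at least $\eta-o(1)$. This contradicts Proposition~\ref{prop:list}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sub}]
Take $q=1/2$ and $p=1/2+\Delta$ with $\Delta=4\lambda\log N$. Then \eqref{eq:reg} and \eqref{eq:snr} hold with $\eps/2$. Apply Lemma~\ref{lem:kernel} to each entry of the adjacency matrix of $G\sim\calG(N,K,p,q)$, with $P=\mathcal N(\lambda,1)$, $Q=\mathcal N(0,1)$ and $E=[-\log N,\log N]$. For every $S$, the result is within total variation $N^{-\omega(1)}$ of the Gaussian model. The claim now follows from Theorem~\ref{thm:main}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:pc}}

Let $n=N$, $k=\lfloor n^{1/2-\eps/8}\rfloor$ and $h=K/k\ge n^{\eps/8}$. Define $\lambda$ by $\Phi(\Phi^{-1}(q)+\lambda)=p$. Then $\lambda=\Theta(p-q)$ and $\lambda h=O(n^{-3\eps/8})$. Put
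\[
\zeta=\lambda\rho\sqrt n\log^2n\le n^{-\eps/4},\qquad t=\lceil8/\eps\rceil,\qquad s_j=\zeta^j,\qquad\tau=\sum_{j=1}^ts_j^2,\qquad B=\lceil2/\eps\rceil .
\]

\emph{The distribution.} Let $x$ have independent coordinates with
\[
\Prob\{x_i=\ell\}\propto\frac{\omega^\ell e^{\tau\ell^2/2}}{\ell!},\qquad\ell=0,1,\dots,B,
\]
where $\omega=(1+o(1))\rho$ is chosen so that $\Prob\{x_i\ne0\}=\rho$. Let $S$ be the support of $x$, and let $p_{uv}=\Phi(\Phi^{-1}(q)+\lambda x_ux_v)$. Then (a) holds, and (b) holds with the subset $\{i:x_i\ge2\}$.

\emph{The reduction.} Apply Lemma~\ref{lem:gauss} to an instance of $\PC(n,k)$, obtaining $X\in\Sym_m$ with $m=4n$. Draw $x^\circ$ from the prior above, and draw $y_1,\dots,y_t$ as in Section~\ref{sec:comp}. With $w_j=\sum_{i\le j}s_iy_i$, put $\mu_j(i)=\omega e^{w_j(i)}$, and define $d_j$ and $\nu$ as before.

For $a\in[m]$, let $r_a$ have independent Poisson coordinates with means $\mu_t(i)/k$. Let $U$ have columns $r_a-\nu/k$. Form $Y$ by \eqref{eq:Y}, and join $u$ and $v$ if $Y_{uv}>-\Phi^{-1}(q)$. Under $H_1^{\rm C}$, put $x=\sum_{a\in C}r_a$, so that $U\one_C=x-\nu$.

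\emph{The law of $x$.} Let $\calE$ be the event of Appendix~\ref{app:gauss}. It has probability $1-o(1)$, and on it $\rho/2\le\mu_j(i)\le2\rho$ for all $i,j$. Given the observations, the $x_i$ are independent Poisson variables with means $\mu_t(i)$. The posterior of $x_i^\circ$ is proportional to
\[
\frac{\omega^\ell e^{\tau\ell^2/2}}{\ell!}\;e^{\ell w_t(i)-\tau\ell^2/2}=\frac{\mu_t(i)^\ell}{\ell!},\qquad0\le\ell\le B .
\]
This is the same Poisson law, conditioned to be at most $B$. On $\calE$, the two product laws are within total variation $n(2\rho)^{B+1}=o(1)$. So we may replace the law of $(x,y_1,\dots,y_t)$ by that of $(x^\circ,y_1,\dots,y_t)$, keeping the conditional law of all other variables, at a cost of $o(1)$. Lemma~\ref{lem:assemble} then applies.

\emph{Norm bounds.} We verify these under the original law. On $\calE$ we have $|d_j(i)|\le2\rho s_j|y_j(i)|$ for $j\ge1$. Hence \eqref{eq:d} and \eqref{eq:T} hold with $\rho$ in place of $\rho_0$.

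The vectors $r_a-\mu_t/k$ are independent and centered, and their covariance matrices sum to a matrix of norm at most $2\rho m/k=8h$. Except with probability $n^{-\omega(1)}$, we have $\|r_a\|_1\le4h$ and $\|r_a\|_\infty\le\log n$, and then $\|r_a-\mu_t/k\|^2\le9h\log n$. Replacing a vector by $0$ when this bound fails can only decrease its second moment matrix. So \eqref{eq:chernoff} applies with $u=h\log^3n$, and \eqref{eq:U} follows as before, with probability $1-o(1)$.

Consequently $(x,Y)$ is close to $(x,\lambda xx^\top+W)$, with $x$ drawn from the prior. The output graph and the support $S$ of $x$ are therefore close to the distribution defined above.

\emph{Decoding.} If $a\in C$, the support of $r_a$ lies in $S$. If $a\notin C$, then $r_a$ is independent of $x$ given the observations. On $\calE\cap\{|S|\le n/2\}$, the sum $\sum_{i\notin S}r_a(i)$ is Poisson with mean at least $h/4$, so it vanishes with probability at most $e^{-h/4}$. Thus $C=\{a:\mathrm{supp}(r_a)\subset S\}$ with probability $1-o(1)$.

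An algorithm that outputs $S$ with probability bounded away from zero along a subsequence would therefore find the planted clique with such a probability. As in the proof of Proposition~\ref{prop:list}, this contradicts Hypothesis~\ref{hyp:pc}, which proves (c). \qed

\end{document}
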